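\documentclass[12pt,notitlepage]{amsart}
\usepackage{latexsym,amsfonts,amssymb,amsmath,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\PP}{\mathbf P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cont}{cont}
\DeclareMathOperator{\disc}{disc}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{Pair correlation of eigenvalues on products of flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Berry and Tabor \cite{BT} conjectured that the energy levels of a typical integrable system are locally distributed like a Poisson process. The basic example is a flat torus, whose eigenvalues are the values of a positive definite quadratic form at integer points. Here the pair correlation is known to be Poissonian for almost every torus, by Sarnak \cite{Sarnak} in dimension $d=2$ and by VanderKam \cite{V1,V2} for $d\geq 4$. Blomer and Li \cite{BL} treated random rectangular tori.

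Much less is known for an individual torus. Eskin, Margulis and Mozes \cite{EMM2} settled the case $d=2$ under an explicit Diophantine condition, and Lindenstrauss, Mohammadi and Wang \cite{LMW} obtained a rate of convergence. For $d\geq3$ the mean spacing tends to zero, so one has to count values of an indefinite form in shrinking intervals. Marklof \cite{Marklof} did this for the standard torus with a Diophantine magnetic flux. Without flux, Kim, Marklof and Welsh \cite{KMW} recently proved the conjecture for the pair correlation of Diophantine rectangular tori of dimension three. They expect the same for $d \geq 4$, and leave this open.

In this paper we treat every dimension $d\geq 4$. We also go beyond rectangular tori, which are products of circles, and allow factors of any dimension provided that there are enough of them.

Let $A_1,\dots,A_k$ be positive definite symmetric matrices of sizes $n_1,\dots,n_k$. Put $d=\sum n_i$ and
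\begin{equation}
 Q(m)=\sum_{i=1}^k m_i^{T}A_im_i,\qquad m=(m_1,\dots,m_k)\in\R^{n_1}\times\dots\times\R^{n_k}.
\end{equation}
The numbers $Q(m)$, $m\in\Z^d$, form the spectrum of a Riemannian product of $k$ flat tori. More generally, let $\TT$ be the flat torus with spectrum $Q(m)$, $m\in\mathcal L$, where $\mathcal L\subset\Z^d$ is a subgroup of finite index. Every torus commensurable with a product arises in this way.

For a nonempty set $I\subset\{1,\dots,k\}$ let $D_I=\sum_{i\in I}n_i(n_i+1)/2$, and let $A_I\in\R^{D_I}$ be the vector of entries on and above the diagonals of the $A_i$, $i\in I$. We call $A=(A_1,\dots,A_k)$ \emph{Diophantine} if for all $I$ and all $\eps>0$,
\begin{equation}
\label{eq:dioph}
 |B\cdot A_I|\gg_{\eps}|B|^{1-D_I-\eps}\qquad (0\neq B\in\Z^{D_I}).
\end{equation}
This is unaffected by scaling $A$, and it holds for almost all $A$. By Schmidt's theorem \cite{Schmidt2}, it also holds whenever the entries in question are algebraic and linearly independent over $\Q$.

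The form $Q$ is invariant under the $2^k$ \emph{sign changes} $m\mapsto(\pm m_1,\dots,\pm m_k)$. By \eqref{eq:dioph} these account for all coincidences $Q(m)=Q(m')$ on $\Z^d$. We remove them by listing the \emph{distinct} eigenvalues $0=\lambda_0<\lambda_1<\cdots$ of $\TT$. Let $\cM$ be the union of the images of $\mathcal L$ under the sign changes, and let $\varrho$ be its density in $\Z^d$. Then
\begin{equation}
 \xi_j=2^{-k}\varrho\,\vol\{Q\leq1\}\,\lambda_j^{d/2}
\end{equation}
is a sequence with mean spacing one. We prove the following.

\begin{theorem}
\label{thm:main}
Let $A$ be Diophantine and put $n=\max n_i$. Assume one of the conditions
\begin{enumerate}
\item[(i)] $d>n^2(n+1)$;
\item[(ii)] $n\geq2$, all but one of the $n_i$ equal $1$, and $d>n^2$;
\item[(iii)] $n=2$ and $d=4$.
\end{enumerate}
Then for all real $a<b$,
\begin{equation}
\label{eq:main}
 \lim_{R\to\infty}\frac1R\,\#\{(j,l): j\neq l,\ \xi_j\leq R,\ a\leq \xi_l-\xi_j\leq b\}=b-a.
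\end{equation}
\end{theorem}

For $n=1$, part (i) covers Diophantine rectangular tori in every dimension $d\geq3$. (For $d=3$ the hypothesis in \cite{KMW} is weaker than \eqref{eq:dioph}.) Part (ii) says that a torus of any dimension $n$ acquires Poissonian pair correlation once it is multiplied by more than $n^2-n$ circles, subject to \eqref{eq:dioph}. Part (iii) includes every Diophantine product of two $2$-tori, for example
\[
 A_1=\begin{pmatrix}2&2^{1/6}\\2^{1/6}&2^{1/3}\end{pmatrix},\qquad A_2=\sqrt2\,A_1.
\]
If $n\geq2$, the eigenvalues span a $\Q$-vector space of dimension greater than $d$, so $\TT$ is not commensurable with a rectangular torus. Thus we obtain explicit examples of this kind in every dimension $d\geq4$. Products have measure zero among all tori, so the results of \cite{V1,V2} do not apply to them.

We do not settle the conjecture for all Diophantine tori. The proof needs the product structure, and it misses products with too few factors, such as a $2$-torus times a single circle. It gives no rate of convergence.

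Theorem \ref{thm:main} is a consequence of a smoothed asymptotic formula. Write $\omega_f(\lambda)=\frac{d}{d\lambda}\int_{Q\leq\lambda}f$.

\begin{theorem}
\label{thm:smooth}
Keep the hypotheses of Theorem \ref{thm:main}. Let $f\in C_c^\infty(\R^d)$ be real and invariant under the sign changes. Let $\phi$ be continuous and integrable on $\R$, with $\widehat\phi$ compactly supported, and put
\begin{equation}
 S=N^{-d}\sum_{m,m'\in\cM}f(m/N)f(m'/N)\,\phi\big(N^{d-2}(Q(m)-Q(m'))\big).
\end{equation}
Then
\begin{equation}
\label{eq:smooth}
 \lim_{N\to\infty}S=2^k\varrho\,\phi(0)\int_{\R^d} f^2+\varrho^2\,\widehat\phi(0)\int_0^\infty\omega_f^2 .
\end{equation}
\end{theorem}
The weights are removed in Section \ref{section:unsmoothing}.

The sum $S$ is an average of an unbounded theta function along a unipotent orbit, and the difficulty is to control the time this orbit spends near the cusps. We majorize the cusps by trigonometric polynomials and integrate term by term. If all $k$ factors are used, the error term is too large. If too few are used, the main term is too large. Cancellation in a matrix analogue of the Ramanujan sum opens a range in between where both are acceptable.

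\section{Acknowledgements}
Several parts of the framework are borrowed. The passage to a theta function, with a separate treatment of small times, follows \cite{Marklof} and \cite{KMW}. Combining Ratner's theorem with a moment of order greater than one for a height function is the strategy of \cite{EMM1}. The use of $SL_2$ in Section \ref{section:equi} follows Shah \cite{Shah}. The sums in Section \ref{section:Ramanujan} are the coefficients of Siegel's singular series. The new part is the proof of the moment bound, Theorem \ref{thm:moment}. For three circles, \cite{KMW} proves such a bound by a different method, based on Margulis functions and effective equidistribution.

\section{Prerequisites on symplectic lattices}
Throughout, $e(x)=e^{2\pi ix}$ and $N$ is large. Implied constants may depend on $A$, $\mathcal L$, $\eps$ and the test functions. In this section, and in Sections \ref{section:Ramanujan} and \ref{section:majorant}, $n$ is any positive integer.

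For $X\in\Sym_n(\R)$, the space of symmetric matrices, define elements of $Sp_{2n}(\R)$ by
\[
 u(X)=\begin{pmatrix}I&0\\X&I\end{pmatrix},\qquad a_N=\begin{pmatrix}N^{-1}I&0\\0&NI\end{pmatrix}.
\]
Note that $a_Nu(X)=u(N^2X)a_N$. For $g\in Sp_{2n}(\R)$ and a rational Lagrangian subspace $L\subset\R^{2n}$, let $\|gL\|$ be the covolume of $g(L\cap\Z^{2n})$ in $gL$. Our height function is
\[
 \alpha(g)=\max\big(1,\ \max_L\|gL\|^{-1}\big).
\]
By Siegel's reduction theory, $g=h\,\mathrm{diag}(b_1,\dots,b_n,b_1^{-1},\dots,b_n^{-1})\gamma$ with $h$ in a fixed compact set, $0<b_j\ll1$ and $\gamma\in Sp_{2n}(\Z)$. Then $\alpha(g)\gg(b_1\cdots b_n)^{-1}$. It follows that the sets $\{\alpha\leq Y\}$ are relatively compact modulo $Sp_{2n}(\Z)$, and that
\begin{equation}
\label{eq:Lipschitz}
 \sum_{x\in\Z^{2n}}(1+|gx|)^{-4n}\ll\alpha(g).
\end{equation}

Let $\Gamma(\ell)$ be the principal congruence subgroup of level $\ell$. For a Schwartz function $W$ and a class $x_0$ modulo $\ell$, Siegel's mean value formula states that
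\begin{equation}
\label{eq:Siegel}
 \int_{Sp_{2n}(\R)/\Gamma(\ell)}\ \sum_{0\neq x\equiv x_0\ (\ell)}W(gx)\,dg=\ell^{-2n}\int_{\R^{2n}}W,
\end{equation}
where $dg$ is the invariant probability measure. See \cite{KY} for $\ell=1$. In general, invariance shows that the left side is $c(x_0)\int W$. Dilating $W$ and using Fatou's lemma gives $c(x_0)\geq\ell^{-2n}$, and the $c(x_0)$ sum to $1$.

We next describe the rational Lagrangians. Let $V$ be the projection of $L$ to the first $n$ coordinates, let $r=\dim V$, and let $h(V)$ be the covolume of $V_\Z=V\cap\Z^n$. There is a unique rational symmetric bilinear form $M$ on $V$ such that
\[
 L=\{(v,w): v\in V,\ w\cdot v'=-M(v,v')\text{ for all }v'\in V\}.
\]
Let $\nu(M)$ be the index of $\{v\in V_\Z: M(v,V_\Z)\subset\Z\}$ in $V_\Z$. In particular $\nu(M)M$ is integral. Write forms on $V$ in an orthonormal basis, and put $\Delta(Z)=\det(I+Z^2)^{1/2}$. Then
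\begin{equation}
\label{eq:covol}
 \|a_Nu(X)L\|=\nu(M)\,h(V)^2N^{n-2r}\Delta\big(N^2(X|_V-M)\big).
\end{equation}
Indeed, the part of the lattice lying in $\{0\}\times V^\perp$ has covolume $N^{n-r}h(V)$. The projection orthogonal to this part consists of the vectors $N^{-1}(v,N^2(X|_V-M)v)$, with $v$ in the above sublattice of index $\nu(M)$. By \eqref{eq:covol} we have $\alpha(a_Nu(X))\leq N^n$.

Clearly $\Delta(Z)\gg|Z|$ and $\Delta(Z)\geq|\det Z|$. Moreover, for $K\geq1$,
\begin{equation}
\label{eq:star}
 \vol\{Z\in\Sym_r(\R):\Delta(Z)\leq K\}\ll K^r .
\end{equation}
To see this, localize the eigenvalues to $1+|z_j|\asymp K_j$ with $K_1\geq\dots\geq K_r$ dyadic. By Weyl's integration formula this set has volume $\ll\prod K_j^{r+1-j}$. Summing over $K_1\ll K/(K_2\cdots K_r)$ gives $K^r\prod_{j\geq2}K_j^{1-j}$, which is summable.

We also use Schmidt's bound \cite{Schmidt1}: there are $O(R^n)$ rational subspaces $V\subset\R^n$ with $h(V)\leq R$.

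Finally we quote Ratner's measure classification together with the linearization theorem of Dani and Margulis. See \cite{Ratner}, \cite[Theorem 3.4]{DM}, \cite[Theorem 2.2]{MS} and \cite[Theorem 4.1]{Shah}.
\begin{theorem}
\label{thm:Ratner}
Let $\Gamma$ be a lattice in a connected Lie group $G$, and let $U=\{u_s\}$ be a one-parameter unipotent subgroup. Let $g_j\in G$, and let $I_j$ be intervals whose lengths tend to infinity. Suppose that the uniform probability measures on $\{u_sg_j\Gamma:s\in I_j\}$ converge to a probability measure which is not $G$-invariant. Then there is a closed connected subgroup $F\neq G$, containing a conjugate of $U$, with the following properties. If $p$ spans the line $\bigwedge^{\dim F}\mathrm{Lie}(F)$ in $\bigwedge^{\dim F}\mathrm{Lie}(G)$, then $\Gamma p$ is closed and discrete, and there are $\gamma_j\in\Gamma$ such that $\sup_{s\in I_j}|u_sg_j\gamma_jp|$ stays bounded as $j\to\infty$.
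\end{theorem}

\section{Initial steps}
By Fourier inversion,
\begin{equation}
\label{eq:Stheta}
 S=\int_{\R}\widehat\phi(\tau)\,|\theta(N^{d-2}\tau)|^2d\tau,\qquad
 \theta(t)=N^{-d/2}\sum_{m\in\cM}f(m/N)e(tQ(m)).
\end{equation}
Fix $q$ such that $\cM$ is a union of classes modulo $q$. For $|t|\leq N^{-3/2}$ we apply Poisson summation in each class. The nonzero frequencies are negligible, by repeated integration by parts, so
\[
 \theta(t)=\varrho N^{d/2}\int_0^\infty\omega_f(\lambda)e(tN^2\lambda)\,d\lambda+O(N^{-d}).
\]
By Plancherel's theorem, the part of \eqref{eq:Stheta} with $|N^{d-2}\tau|\leq N^{-3/2}$ therefore tends to
\begin{equation}
\label{eq:major}
 \varrho^2\,\widehat\phi(0)\int_0^\infty\omega_f^2 .
\end{equation}

For the remaining range, let $G=\prod_iSp_{2n_i}(\R)$ and let $\Gamma$ be the product of the groups $\Gamma(2q)$. We use the notation $a_N$ and $u(\cdot)$ componentwise in $G$.
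\begin{lemma}
\label{lemma:Theta}
There is a continuous function $\Theta$ on $G/\Gamma$ such that
\[
 |\theta(t)|^2=\Theta(a_Nu(2qtA)),\qquad \Theta(g)\ll\prod_i\alpha(g_i),\qquad
 \int_{G/\Gamma}\Theta\,dg=2^k\varrho\int_{\R^d} f^2 .
\]
\end{lemma}
\begin{proof}
Expand $|\theta(t)|^2$ and put $m=m'+v$. Regarding $A$ as block diagonal, we have $Q(m)-Q(m')=2(m'+v/2)^TAv$. Poisson summation in $m'$ modulo $q$ gives the first identity, with $\Theta(g)=\sum_{x\in\Z^{2d}}\kappa(x)W(gx)$ and
\begin{gather*}
 W(y,z)=\int_{\R^d}f(x+\tfrac y2)f(x-\tfrac y2)\,e\Big(\frac{x\cdot z}q\Big)dx,\\
 \kappa(v,w)=q^{-d}\sum_{b\bmod q}1_\cM(b)1_\cM(b+v)\,e\Big(-\frac{(2b+v)\cdot w}{2q}\Big).
\end{gather*}
Here $W$ is a Schwartz function and $\kappa$ has period $2q$. The bound for $\Theta$ follows from \eqref{eq:Lipschitz}.

To find the mean, sort the terms by the set $J$ of blocks in which $x$ is nonzero, and put $d_J=\sum_{i\in J}n_i$. By \eqref{eq:Siegel}, the contribution of $J$ is the average of $\kappa$ times the integral of $W$, both over the vectors supported on $J$. The average over $w$ forces $v_i\equiv-2b_i\pmod{2q}$ for $i\in J$. Then $b+v$ is congruent to a sign change of $b$, so the average of $\kappa$ is $(2q)^{-d_J}\varrho$. By Fourier inversion and the symmetry of $f$, the integral of $W$ is $(2q)^{d_J}\int f^2$. Each of the $2^k$ sets $J$ thus contributes $\varrho\int f^2$.
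\end{proof}

Put $\alpha_i(t)=\alpha(a_Nu(tA_i))$. Sections \ref{section:Ramanujan}--\ref{section:four} prove the following bound.
\begin{theorem}
\label{thm:moment}
Under the hypotheses of Theorem \ref{thm:main} there is $\beta>1$ such that, for $T\asymp N^{d-2}$,
\begin{equation}
 \frac1T\int_{N^{-3/2}\leq|t|\leq T}\big(\alpha_1(t)\cdots\alpha_k(t)\big)^{\beta}\,dt\ll1 .
\end{equation}
\end{theorem}

We first collect the consequences of \eqref{eq:dioph} that will be needed.
\begin{lemma}
\label{lemma:dioph}
Let $A$ be Diophantine. Let $I$ be nonempty, $D=D_I$, $R\geq1$ and $\eta>0$. In {\rm(b)} and {\rm(c)} assume $D\geq2$.
\begin{enumerate}
\item[(a)] There are $O(\eta R^{D-1+\eps})$ nonzero $B\in\Z^D$ with $|B|\leq R$ and $|B\cdot A_I|\leq\eta$.
\item[(b)] Every nonzero $M\in\Z^D$ satisfies $\dist(M,\R A_I)\gg|M|^{-1/(D-1)-\eps}$. There are $O(\eta^{D-1}R^{1+\eps})$ such $M$ with $|M|\leq R$ and $\dist(M,\R A_I)\leq\eta$.
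\item[(c)] There are $D$ linearly independent $B\in\Z^D$ with $|B|\ll R^{1+\eps}$ and $|B\cdot A_I|\ll R^{1-D+\eps}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The numbers $B\cdot A_I$ with $|B|\leq R$, including $0$, are separated by $\gg R^{1-D-\eps}$. This gives (a).

For (b) write $M=sA_I+E$ with $E\perp A_I$. We may assume $|E|\leq|M|/2$, so that $|s|\asymp|M|$. By the pigeonhole principle there is an integral $B\neq0$ with $B\cdot M=0$ and $|B|\ll|M|^{1/(D-1)}$. Then $|M||B|^{1-D-\eps}\ll|sB\cdot A_I|\leq|B||E|$, which is the first claim. Hence the integer points with $|M|\leq R$ have projections to $A_I^\perp$ separated by $\gg R^{-1/(D-1)-\eps}$, and the second claim follows.

For (c), the convex body $|B|\leq R$, $|B\cdot A_I|\leq R^{1-D}$ has volume $\asymp1$. Its first minimum is $\gg R^{-\eps}$ by \eqref{eq:dioph}. Now apply Minkowski's second theorem.
\end{proof}

\section{A matrix Ramanujan sum}
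\label{section:Ramanujan}
Let $\cH_n$ be the set of symmetric matrices $B$ for which the quadratic form $B[x]=x^TBx$ has integer coefficients. Let $\cont(B)$ be their greatest common divisor. The characters of the torus $\Sym_n(\R/\Z)$ are $X\mapsto e(\tr BX)$ with $B\in\cH_n$. The trace pairing identifies $\prod_{i\in I}\cH_{n_i}$ with the lattice of vectors $B$ in \eqref{eq:dioph}. Define
\[
 S_c(B)=\sum_{\substack{M\in\Sym_n(\Q/\Z)\\ \nu(M)=c}}e(\tr BM).
\]
This is even in $B$ and multiplicative in $c$. For $n=1$ it is the Ramanujan sum.

\begin{lemma}
\label{lemma:Ramanujan}
For $H\geq1$ and $0\neq B\in\cH_n$,
\begin{equation}
 \sum_{c\leq H}\frac{S_c(0)}{c^n}\ll H,\qquad \sum_{c\leq H}\frac{|S_c(B)|}{c^n}\ll(H|B|)^\eps .
\end{equation}
\end{lemma}
\begin{proof}
Let $c=p^l$ with $l\geq1$. View $M$ as a symmetric form on $\Z^n$ with values in $\Q/\Z$. The quotient of $\Z^n$ by its radical is $\bigoplus_j\Z/p^{l_j}\Z$, where $l_1\geq\dots\geq l_n\geq0$ and $\sum l_j=l$.

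The possible radicals of a given type form one orbit of $GL_n(\Z_p)$. The stabilizer is defined by $p^{l_i-l_j}\mid g_{ij}$ for $i<j$, so there are $O(p^{\sum(n+1-2j)l_j})$ of them. The quotient carries $p^{\sum jl_j}$ symmetric forms. Hence the type accounts for $O(p^{ln-\sum(j-1)l_j})$ matrices $M$. Summing geometric series, the types with $l_2\geq1$ account for $O(p^{ln-1})$ matrices in all, uniformly in $l$.

The remaining matrices are $M=sxx^T/p^l$, where $s$ is a unit modulo $p^l$ and $x$ runs over representatives of $\mathbb P^{n-1}(\Z/p^l\Z)$. There are $p^{l(n-1)}(1+O(1/p))$ such $x$. Therefore
\begin{equation}
\label{eq:S0}
 |S_c(B)|\leq S_c(0)\leq c^n\prod_{p\mid c}\big(1+O(1/p)\big).
\end{equation}
The product has bounded mean value, which proves the first estimate.

Suppose now that $p\nmid\cont(B)$. The sum over $s$ is the Ramanujan sum modulo $p^l$ at $B[x]$. It has absolute value at most $1$ unless $p\mid B[x]$, and this happens for a proportion $O(1/p)$ of the $x$. Hence $S_{p^l}(B)\ll p^{ln-1}$. Using \eqref{eq:S0} at the other primes,
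\[
 \sum_{c\geq1}\frac{|S_c(B)|}{c^{n+\eps}}\leq\prod_p\big(1+O_\eps(p^{-1-\eps})\big)\prod_{p\mid\cont(B)}O_\eps(1)\ll|B|^\eps ,
\]
which proves the second estimate.
\end{proof}

\section{Majorants for the cusp}
\label{section:majorant}
\begin{lemma}
\label{lemma:majorant}
Let $1\leq Y\leq N^n$ and $H=N^n/Y$. There is a trigonometric polynomial
\[
 F(X)=\sum_{B\in\cH_n,\ |B|\ll N^2}\widehat F(B)e(\tr BX)\geq0
\]
such that $F(X)\geq1$ whenever $\alpha(a_Nu(X))\geq Y$, and
\begin{equation}
\label{eq:Fhat}
 \widehat F(0)\ll Y^{-n-1+\eps},\qquad \widehat F(B)\ll N^{-n(n+1)+\eps}H^n\quad(B\neq0).
\end{equation}
\end{lemma}
Since $Y^{-n-1}=N^{-n(n+1)}H^{n+1}$, the nonzero coefficients save essentially a factor $H$.
\begin{proof}
For $Y=1$ take $F=1$, so assume $Y>1$. If $X$ moves by at most $N^{-2}$, each covolume $\|a_Nu(X)L\|$ changes by at most a constant factor $C$. Let $E(X)$ be the number of $L$ with $\|a_Nu(X)L\|\leq C/Y$. This is a function on $\Sym_n(\R/\Z)$, and it is at least $1$ within distance $N^{-2}$ of the set to be majorized. Convolve $E$ with the Fej\'er kernel of order $\lceil N^2\rceil$ in each coordinate, and let $F$ be a large constant multiple of the result. It suffices to prove \eqref{eq:Fhat} for $E$, with $|B|\ll N^2$.

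Write $E=\sum_rE_r$ according to $r=\dim V$. By \eqref{eq:covol} and unfolding,
\begin{equation}
\label{eq:unfold}
 \widehat{E_n}(B)=N^{-n(n+1)}\int_{\Sym_n(\R)}e\Big(-\frac{\tr BZ}{N^2}\Big)\sum_{c\leq CH/\Delta(Z)}S_c(B)\,dZ .
\end{equation}
By \eqref{eq:star} this is $\ll N^{-n(n+1)}\sum_{c\leq CH}|S_c(B)|(H/c)^n$. Lemma \ref{lemma:Ramanujan} now gives $\widehat{E_n}(0)\ll Y^{-n-1}$, as well as the required bound for $B\neq0$.

We have $E_0=0$. Let $1\leq r<n$ and $j=n-r$. For fixed $V$, the condition on $M$ reads
\[
 \nu(M)\Delta\big(N^2(X|_V-M)\big)\leq H_V:=CHN^{-2j}h(V)^{-2}.
\]
Restriction to $V$ maps Haar measure on $\Sym_n(\R/\Z)$ to Haar measure on the torus of forms on $V$ modulo those integral on $V_\Z$. In orthonormal coordinates the latter torus has volume $h(V)^{-r-1}$. The calculation just made, now in dimension $r$, shows that $V$ contributes
\[
 \ll h(V)^{r+1}N^{-r(r+1)}H_V^{r+1}
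\]
to $\widehat{E_r}(0)$. Only $V$ with $H_V\geq1$ occur, so $h(V)\ll H^{1/2}N^{-j}$. By Schmidt's bound, the sum of $h(V)^{-r-1}$ over these is $\ll(H^{1/2}N^{-j})^{j-1}\log N$. Since $(r+2j)(r+1)+j(j-1)=n(n+1)$, we obtain
\[
 |\widehat{E_r}(B)|\leq\widehat{E_r}(0)\ll N^{-n(n+1)}H^{n-(j-1)/2}\log N .
\]
This is acceptable for $B\neq0$. It is also acceptable for $B=0$, because $HY=N^n$ implies $H^{-1}\log N\ll\log 2Y$.
\end{proof}

\section{Bounding the moment}
\label{section:moment}
Let $T\asymp N^{d-2}$. For a condition on $t$, let $\PP(\cdot)$ denote $T^{-1}$ times the measure of the set of $t$ with $N^{-3/2}\leq|t|\leq T$ that satisfy it.

\subsection{A general bound}
\begin{lemma}
\label{lemma:general}
Let $I$ be nonempty, $1\leq Y_i\leq N^{n_i}$ and $H_i=N^{n_i}/Y_i$. Then
\begin{equation}
\label{eq:general}
 \PP(\alpha_i\geq Y_i\text{ for all }i\in I)\ll\prod_{i\in I}Y_i^{-n_i-1+\eps}+N^{-d+\eps}\prod_{i\in I}H_i^{n_i}.
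\end{equation}
\end{lemma}
\begin{proof}
Take the majorants $F_i$ from Lemma \ref{lemma:majorant}, and a Schwartz function $\psi\geq1_{[-1,1]}$ with $\widehat\psi$ compactly supported. The left side of \eqref{eq:general} is at most
\begin{equation}
\label{eq:termwise}
 \frac1T\int_\R\psi\Big(\frac tT\Big)\prod_{i\in I}F_i(tA_i)\,dt=\sum_{B=(B_i)}\widehat\psi(-T\,B\cdot A_I)\prod_{i\in I}\widehat{F_i}(B_i).
\end{equation}
The term $B=0$ gives the first term in \eqref{eq:general}. Sort the others by $J=\{i:B_i\neq0\}$. By Lemma \ref{lemma:dioph}(a), the number of terms for a given $J$ is
\[
 \ll T^{-1}N^{2(D_J-1)+\eps}\asymp N^{2D_J-d+\eps}.
\]
By \eqref{eq:Fhat}, each is $\ll N^{-2D_J+\eps}\prod_{i\in J}H_i^{n_i}$. As every $H_i\geq1$, the lemma follows.
\end{proof}

The very largest values of the height do not occur at all.
\begin{lemma}
\label{lemma:top}
If $N^{-3/2}\leq|t|\leq T$, then $\alpha_1(t)\cdots\alpha_k(t)<N^{d-1/4}$.
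\end{lemma}
\begin{proof}
Suppose not. Then $\alpha_i(t)\geq N^{n_i-1/4}$ for each $i$. By \eqref{eq:covol}, the Lagrangian attaining $\alpha_i(t)$ has $r=n_i$, and the corresponding matrices $M_i$ satisfy
\[
 \prod_i\nu(M_i)\Delta\big(N^2(tA_i-M_i)\big)\leq N^{1/4}.
\]
Put $c=\prod\nu(M_i)$. Then $M=(cM_i)_i$ is integral and $|M-ctA|\ll N^{-7/4}$. If $M=0$ then $|t|\ll N^{-7/4}$, which is excluded. Otherwise $0<|M|\ll N^{d-7/4}$. We apply Lemma \ref{lemma:dioph}(b) with $I=\{1,\dots,k\}$, for which $D_I\geq d$. It gives $|M-ctA|\gg N^{-1}$, a contradiction.
\end{proof}

\subsection{Choosing the factors}
\begin{lemma}
\label{lemma:choice}
Assume {\rm(i)} or {\rm(ii)}. There is $\delta>0$ with the following property. Whenever $y_i,h_i\geq0$ and $y_i+h_i=n_i$, there is a nonempty set $I$ such that
\begin{equation}
\label{eq:choice}
 \sum_{i\in I}(n_i+1)y_i\geq(1+\delta)\sum_{i=1}^ky_i,\qquad
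 \sum_{i\in I}n_ih_i\leq(1-\delta)\sum_{i=1}^kh_i .
\end{equation}
\end{lemma}
\begin{proof}
Assume (i). Order the indices so that $y_i/n_i$ decreases, and hence $h_i/n_i$ increases. Let $I$ be the longest initial segment with $\sum_In_i^2<d$. Its complement $I^c$ is nonempty, so $\sum_In_i^2\geq d-n^2>n^3$. Therefore $\sum_In_i>n^2$ and $\sum_In_i(n_i+1)>d$. We have shown that
\[
 \sum_In_i(n_i-1)<\sum_{I^c}n_i<\sum_In_i^2 .
\]
All three sums are integers less than $d$. The ordering then gives
\[
 \sum_{I^c}y_i\leq\Big(1-\frac1d\Big)\sum_In_iy_i,\qquad
 \sum_I(n_i-1)h_i\leq\Big(1-\frac1d\Big)\sum_{I^c}h_i .
\]
Also $\sum_iy_i\leq2\sum_In_iy_i$ and $\sum_ih_i\leq d\sum_{I^c}h_i$. Hence \eqref{eq:choice} holds with $\delta=d^{-2}$.

Assume (ii), with $n_1=n$. The number of circles is $b=d-n\geq n^2-n+1\geq3$. Put $y'=\sum_{i\geq2}y_i$ and $h'=b-y'$. There are three cases.

If $y'\leq\frac54y_1$, take $I=\{1\}$. Then $(n+1)y_1\geq\frac43(y_1+y')$. Moreover
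\[
 h'-(n-1)h_1\geq1+(n-\tfrac94)y_1\geq\tfrac12,
\]
so that $nh_1\leq(1-\frac1{2d})(h_1+h')$.

If $y'>\frac54y_1$ and $h_1\geq h'/(2bn)$, take $I=\{2,\dots,k\}$. Then $2y'\geq\frac{10}9(y_1+y')$ and $h'\leq\frac{2bn}{2bn+1}(h_1+h')$.

If $h_1<h'/(2bn)$, let $I$ omit only one circle, chosen with $y_i$ least. The first sum in \eqref{eq:choice} is at least $3y_1+2(1-\frac1b)y'\geq\frac43(y_1+y')$. The second is at most $nh_1+(1-\frac1b)h'\leq(1-\frac1{2b})h'$.
\end{proof}

We can now prove Theorem \ref{thm:moment} in cases (i) and (ii). Split the range of $t$ into sets on which $Y_i\leq\alpha_i(t)<2Y_i$, where the $Y_i\leq N^{n_i}$ are powers of two. Put $Y=\prod Y_i$ and $H=\prod H_i=N^d/Y$. By Lemma \ref{lemma:top} we may assume $H\geq N^{1/4}$. Choose $I$ by Lemma \ref{lemma:choice}, with $Y_i=N^{y_i}$. Lemma \ref{lemma:general} bounds the $\PP$-measure of our set by
\[
 \ll Y^{-1-\delta+\eps}+N^\eps Y^{-1}H^{-\delta}\ll Y^{-1-\delta/(5d)},
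\]
where we used $Y\leq N^d$. After multiplication by $Y^\beta$, the sum over all $(Y_i)$ converges for any $\beta<1+\delta/(5d)$.

\section{Bounds in dimension four}
\label{section:four}
Here we prove Theorem \ref{thm:moment} in case (iii), so $T\asymp N^2$. For a two-dimensional factor, the second term in \eqref{eq:general} is $N^\eps Y^{-2}$, which is just too large. We replace it as follows.
\begin{lemma}
\label{lemma:two}
If $n_i=2$ and $T\asymp N^2$, then $\PP(\alpha_i\geq Y)\ll Y^{-3+\eps}$ for all $Y\geq1$.
\end{lemma}
This suffices. It shows that $\alpha_i$ has bounded moments of every order below $3$. For $(n_1,n_2)=(2,2)$ we conclude by the Cauchy--Schwarz inequality. For $(n_1,n_2,n_3)=(2,1,1)$, the right side of \eqref{eq:general} with $I=\{2,3\}$ is $\ll(Y_2Y_3)^{-2+\eps}$, because $Y_2Y_3\leq N^2$. So $\alpha_2\alpha_3$ has bounded moments of every order below $2$, and H\"older's inequality allows any $\beta<6/5$.

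The proof of Lemma \ref{lemma:two} uses cancellation in the sum over $c$. Fix $i$ with $n_i=2$, and let
\[
 \cB=\{0\neq B\in\cH_2: |B|\ll N^2,\ |\tr BA_i|\ll N^{-2}\},
\]
with arbitrary fixed implied constants.
\begin{lemma}
\label{lemma:Burgess}
We have
\[
 \sum_{B\in\cB}\ \max_{x\ll N^2}\Big|\sum_{c\leq x}S_c(B)\Big|\ll N^{23/4+\eps}.
\]
\end{lemma}
\begin{proof}
By Lemma \ref{lemma:dioph}(a), the set $\cB$ has $O(N^{2+\eps}b^{-3})$ elements of content $b$.

Suppose first that $\disc B=-4\det B$ is not a square. Write $\disc B=D_0\ell^2$, where $D_0$ is a fundamental discriminant with character $\chi$. Kaufhold's formula \cite{Kaufhold} states that
\[
 \sum_{c\geq1}\frac{S_c(B)}{c^s}=\frac{L(s-1,\chi)}{\zeta(s)\zeta(2s-2)}
 \sum_{a\mid\cont(B)}a^{2-s}\sum_{g\mid \ell/a}\mu(g)\chi(g)g^{1-s}\sigma_{3-2s}\Big(\frac{\ell}{ag}\Big).
\]
Thus $S_c(B)$ is the Dirichlet convolution of $c\chi(c)$ with a function $w(c)$ satisfying $\sum|w(c)|c^{-3/2-\eps}\ll\cont(B)^{1/2}N^\eps$. Burgess's bound \cite{Burgess} is $\sum_{c\leq x}\chi(c)\ll x^{1/2}|D_0|^{3/16+\eps}$, and here $D_0\ll N^4$. Partial summation gives
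\[
 \sum_{c\leq x}S_c(B)\ll\cont(B)^{1/2}N^{15/4+\eps}\qquad(x\ll N^2).
\]
These $B$ contribute $O(N^{23/4+\eps})$.

For the other $B$, Lemma \ref{lemma:Ramanujan} bounds the inner sum by $O(N^{4+\eps})$. So it suffices to show that there are $O(N^{7/4+\eps})$ of them. Take $B_1,B_2,B_3$ from Lemma \ref{lemma:dioph}(c) with $R=N^{4/3}$, and let $J=N^{1/2}$. The translates $B'=B+\sum j_lB_l$, with $B\in\cB$ and $|j_l|\leq J$, satisfy the same inequalities as $\cB$ with larger constants. They therefore take $O(N^{2+\eps})$ values.

For fixed $B'$, the polynomial $\disc(B'-\sum j_lB_l)$ is a translate of a nondegenerate ternary quadratic form modulo all but $O(\log N)$ primes $p$. For such $p$ it is a quadratic nonresidue on $p^3/2+O(p^2)$ classes. The large sieve in $\Z^3$ \cite{Kowalski}, with the primes $p\leq J^{1/2}$, shows that it is a square for $O(J^{5/2+\eps})$ of our triples. Counting the pairs $(B,(j_l))$ in two ways, we find $O(N^{2+\eps}J^{-1/2})$ elements of $\cB$ with square discriminant, as required.
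\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:two}]
We may assume that $Y\leq N^2$ and that $Y$ exceeds a large constant. Put $H=N^2/Y$. By \eqref{eq:covol}, if $\alpha_i(t)\geq Y$ then there is $M\in\Sym_2(\Q)$ with
\begin{equation}
\label{eq:event}
 c\,\Delta(Z)\leq H,\qquad\text{where } c=\nu(M),\quad Z=N^2(tA_i-M).
\end{equation}
We claim that for every $K\geq1$,
\begin{equation}
\label{eq:far}
 \PP\big(\text{\eqref{eq:event} holds with }c\leq H/K\big)\ll Y^{-3}(1+N^\eps/K).
\end{equation}

If $M=0$ then $N^4t^2\ll H$. This forces $|t|\ll1/N$, and also $Y\ll N$ since $|t|\geq N^{-3/2}$. The contribution is $\ll N^{-3}\ll Y^{-3}$.

Let $M\neq0$. The entries of $M'=cM$ and the number $c\det M$ are, up to sign, Pl\"ucker coordinates of $L\cap\Z^4$. They are thus integers, and $c\mid\det M'$. From $|Z|\ll H/c$ we get
\[
 \eta:=\dist(M',\R A_i)\ll1/Y,\qquad |M'|\ll TH/K .
\]
As $Y$ is large and $A_i$ is nonsingular, $\det M'\neq0$. So $M'$ determines $c$ up to $O(N^\eps)$ choices.

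Next, $\det Z=N^4\det(A_i)(t-\mu_1)(t-\mu_2)$, where $\mu_1,\mu_2$ are the eigenvalues of $A_i^{-1/2}MA_i^{-1/2}$. They are real, and $|\mu_1-\mu_2|\asymp\eta/c$. The inequality $|\det Z|\leq H/c$ therefore confines $t$ to a set of measure $\ll H/(N^4\eta)$. By Lemma \ref{lemma:dioph}(b), there are $O(N^\eps\eta_0^2TH/K)$ matrices $M'$ with $\eta\asymp\eta_0$. Summing over dyadic $\eta_0\ll1/Y$ gives total measure $\ll N^\eps TY^{-3}/K$. This proves \eqref{eq:far}.

If $Y\geq N^{1/24}$, the lemma follows from \eqref{eq:far} with $K=1$. Otherwise take $K=N^{1/24}$. The solutions of \eqref{eq:event} with $\Delta(Z)>K$ have $c\leq H/K$, so they contribute $O(Y^{-3})$.

For the solutions with $\Delta(Z)\leq K$ we repeat the construction in Lemma \ref{lemma:majorant}, keeping only the terms of $E_n$ with $\Delta(Z)\leq CK$. This restricts the integral in \eqref{eq:unfold} to a set of volume $O(K^2)$. The resulting majorant satisfies
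\[
 \widehat F(0)\ll Y^{-3},\qquad \widehat F(B)\ll N^{-6}K^2\max_{x\ll N^2}\Big|\sum_{c\leq x}S_c(B)\Big|.
\]
By \eqref{eq:termwise} and Lemma \ref{lemma:Burgess}, the contribution is $\ll Y^{-3}+K^2N^{-1/4+\eps}$. This is $O(Y^{-3})$, since $Y^{-3}>N^{-1/8}$.
\end{proof}

\section{Equidistribution}
\label{section:equi}
\begin{lemma}
\label{lemma:equi}
Fix $a<b$ of the same sign, and let $T=N^{d-2}$. As $N\to\infty$, the uniform probability measure on $\{a_Nu(tA)\Gamma: aT\leq t\leq bT\}$ converges to the invariant probability measure on $G/\Gamma$.
\end{lemma}
\begin{proof}
By Theorem \ref{thm:moment} these measures are tight. They are carried by segments of orbits of $U=\{u(sA)\}$, of length $(b-a)N^2T$. Suppose that a subsequence converges to a measure which is not $G$-invariant, and take $F$, $p$ and $\gamma_N$ from Theorem \ref{thm:Ratner}.

Write $aTA=X_N+Z_N$ with $X_N$ bounded and $u(Z_N)\in\Gamma$. Put $p_N=u(Z_N)\gamma_Np\in\Gamma p$. Then
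\begin{equation}
\label{eq:bounded}
 \sup_{0\leq t\leq1}|a_Nu(tA)u(X_N)p_N|\ll1 .
\end{equation}
Both $a_N$ and $U$ lie in the image $G_0$ of the homomorphism
\[
 SL_2(\R)\to G,\qquad
 \begin{pmatrix}x&y\\z&w\end{pmatrix}\mapsto\begin{pmatrix}xI&yA_i^{-1}\\zA_i&wI\end{pmatrix}_{1\leq i\leq k}.
\]
Decompose a vector as $v=v_0+v_1$, where $v_0$ is fixed by $G_0$ and $v_1$ lies in the sum of the nontrivial irreducible subrepresentations. The highest weight component of $u(tA)v_1$ is a polynomial in $t$ that determines $v_1$, and $a_N$ expands this component by at least $N$. Hence
\[
 \sup_{0\leq t\leq1}|a_Nu(tA)v|\gg|v_0|+N|v_1|.
\]
So \eqref{eq:bounded} shows that $p_N$ is bounded. Along a further subsequence, $p_N=p'$ is constant and $X_N\to X$. The same inequality shows that $u(X)p'$ is fixed by $G_0$. In particular $p'$ is fixed by $U$.

The entries of $A$ are linearly independent over $\Q$. By Kronecker's theorem, $\R A+2q\prod\Sym_{n_i}(\Z)$ is dense in $\prod\Sym_{n_i}(\R)$. Thus the connected set of all vectors $u(X')p'$ lies in the closed discrete set $\Gamma p$, and so it is the single point $p'$.

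It follows that $p'$ is fixed by $G_0$ and by every $u(X')$. These generate $G$, because the Weyl element of $G_0$ conjugates the $u(X')$ to the opposite unipotent radical. Therefore $F$ is normal in $G$. It contains $U$, which projects nontrivially to every simple factor. Hence $F=G$, a contradiction.
\end{proof}

We now finish the proof of Theorem \ref{thm:smooth}. By Lemma \ref{lemma:Theta}, the part of \eqref{eq:Stheta} not covered by \eqref{eq:major} is
\[
 \int_{|N^{d-2}\tau|>N^{-3/2}}\widehat\phi(\tau)\,\Theta\big(a_Nu(2qN^{d-2}\tau A)\big)\,d\tau .
\]
By Theorem \ref{thm:moment}, the function $\tau\mapsto\Theta(a_Nu(2qN^{d-2}\tau A))$ is bounded in $L^\beta$ on this part of the support of $\widehat\phi$, uniformly in $N$. With arbitrarily small error we may therefore discard a neighborhood of $\tau=0$, replace $\widehat\phi$ by a step function, and replace $\Theta$ by a bounded continuous truncation. Lemma \ref{lemma:equi} then shows that the limit is
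\[
 \int_\R\widehat\phi\cdot\int_{G/\Gamma}\Theta\,dg=2^k\varrho\,\phi(0)\int_{\R^d}f^2.
\]
Together with \eqref{eq:major}, this gives \eqref{eq:smooth}.

\section{Unsmoothing}
\label{section:unsmoothing}
It remains to derive Theorem \ref{thm:main} from Theorem \ref{thm:smooth}. The pairs with $Q(m)=Q(m')$ are related by a sign change, so they account exactly for the first term in \eqref{eq:smooth}. We subtract them.

Take $f=w\circ Q$, with $w\geq0$ smooth and approximating the indicator function of an interval from above or below. Take for $\phi$ the Beurling--Selberg majorants and minorants of a second interval. Let $\omega(\lambda)=\frac d2\vol\{Q\leq1\}\lambda^{d/2-1}$. We find that for compact intervals $J_1\subset(0,\infty)$ and $J_2\subset\R$, the number of pairs $m,m'\in\cM$ with
\[
 Q(m)/N^2\in J_1,\qquad 0\neq N^{d-2}(Q(m')-Q(m))\in J_2
\]
is
\begin{equation}
\label{eq:boxes}
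 \Big(\varrho^2|J_2|\int_{J_1}\omega^2+o(1)\Big)N^d .
\end{equation}

We claim that only $o(N^d)$ of these pairs have a vanishing block, say $m_i=0$. Cut the range $Q\ll N^2$ into intervals of length $N^{2-d}$. Let $b_s$ be the number of $m\in\cM$ with $Q(m)$ in the $s$-th interval, and let $b'_s$ count those with $m_i=0$. Theorem \ref{thm:smooth} gives $\sum b_s^2\ll N^d$. Now apply it with $0\leq f\leq1$, where $f=1$ on the relevant bounded part of $\{x_i=0\}$ and $f$ is supported in a small neighborhood of that set. As the neighborhood shrinks, $\int f^2$ and $\int\omega_f^2$ tend to zero. Hence $\sum (b'_s)^2=o(N^d)$, and the claim follows from the Cauchy--Schwarz inequality.

Every other pair of eigenvalues is counted exactly $4^k$ times in \eqref{eq:boxes}. Consequently the points
\[
 (\lambda,s)=\big(\lambda_j/N^2,\ N^{d-2}(\lambda_l-\lambda_j)\big),\qquad j\neq l,
\]
each given mass $N^{-d}$, converge vaguely on $(0,\infty)\times\R$ to the measure $(2^{-k}\varrho\,\omega(\lambda))^2\,d\lambda\,ds$.

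Choose $N$ so that $R=2^{-k}\varrho\vol\{Q\leq1\}N^d$. The condition $R/2<\xi_j\leq R$ becomes $2^{-2/d}<\lambda\leq1$. In this range $\xi_l-\xi_j$ is bounded if and only if $s$ is bounded, and then $\xi_l-\xi_j=2^{-k}\varrho\,\omega(\lambda)s+o(1)$. The number of pairs in \eqref{eq:main} with $R/2<\xi_j\leq R$ is therefore asymptotic to
\[
 (b-a)N^d\int_{2^{-2/d}}^12^{-k}\varrho\,\omega(\lambda)\,d\lambda=(b-a)\frac R2 .
\]
Summing over dyadic ranges proves Theorem \ref{thm:main}.

\begin{thebibliography}{99}
\bibitem{BT} M. V. Berry and M. Tabor, \emph{Level clustering in the regular spectrum}, Proc. Roy. Soc. London Ser. A 356 (1977).
\bibitem{BL} V. Blomer and J. Li, \emph{Correlations of values of random diagonal forms}, Int. Math. Res. Not. (2023).
\bibitem{Burgess} D. A. Burgess, \emph{On character sums and $L$-series. II}, Proc. London Math. Soc. 13 (1963).
\bibitem{DM} S. G. Dani and G. A. Margulis, \emph{Limit distributions of orbits of unipotent flows and values of quadratic forms}, Adv. Soviet Math. 16 (1993).
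\bibitem{EMM1} A. Eskin, G. Margulis and S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. 147 (1998).
\bibitem{EMM2} A. Eskin, G. Margulis and S. Mozes, \emph{Quadratic forms of signature $(2,2)$ and eigenvalue spacings on rectangular $2$-tori}, Ann. of Math. 161 (2005).
\bibitem{Kaufhold} G. Kaufhold, \emph{Dirichletsche Reihe mit Funktionalgleichung in der Theorie der Modulfunktion 2. Grades}, Math. Ann. 137 (1959).
\bibitem{KY} D. Kelmer and S. Yu, \emph{The second moment of the Siegel transform in the space of symplectic lattices}, Int. Math. Res. Not. (2021).
\bibitem{KMW} W. Kim, J. Marklof and M. Welsh, \emph{Values of ternary quadratic forms at integers and the Berry--Tabor conjecture for $3$-tori}, arXiv:2601.03209.
\bibitem{Kowalski} E. Kowalski, \emph{The large sieve and its applications}, Cambridge University Press, 2008.
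\bibitem{LMW} E. Lindenstrauss, A. Mohammadi and Z. Wang, \emph{Quantitative equidistribution and the local statistics of the spectrum of a flat torus}, arXiv:2305.18261.
\bibitem{Marklof} J. Marklof, \emph{Pair correlation densities of inhomogeneous quadratic forms. II}, Duke Math. J. 115 (2002).
\bibitem{MS} S. Mozes and N. Shah, \emph{On the space of ergodic invariant measures of unipotent flows}, Ergodic Theory Dynam. Systems 15 (1995).
\bibitem{Ratner} M. Ratner, \emph{On Raghunathan's measure conjecture}, Ann. of Math. 134 (1991).
\bibitem{Sarnak} P. Sarnak, \emph{Values at integers of binary quadratic forms}, in Harmonic analysis and number theory, CMS Conf. Proc. 21 (1997).
\bibitem{Schmidt1} W. M. Schmidt, \emph{Asymptotic formulae for point lattices of bounded determinant and subspaces of bounded height}, Duke Math. J. 35 (1968).
\bibitem{Schmidt2} W. M. Schmidt, \emph{Simultaneous approximation to algebraic numbers by rationals}, Acta Math. 125 (1970).
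\bibitem{Shah} N. A. Shah, \emph{Limit distributions of expanding translates of certain orbits on homogeneous spaces}, Proc. Indian Acad. Sci. Math. Sci. 106 (1996).
\bibitem{V1} J. M. VanderKam, \emph{Pair correlation of four-dimensional flat tori}, Duke Math. J. 97 (1999).
\bibitem{V2} J. M. VanderKam, \emph{Correlations of eigenvalues on multi-dimensional flat tori}, Comm. Math. Phys. 210 (2000).
\end{thebibliography}
\end{document}
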